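\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathsf P}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Elliptic stochastic quantization of the planar free field\\ with hard walls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The two dimensional discrete Gaussian free field, conditioned to avoid one or two hard walls, is studied. For one wall we determine the height of entropic repulsion up to $o(1)$. We also prove that the recentred field has a conformally covariant, non-Gaussian scaling limit: the Liouville field of critical charge with infinite boundary values. For two walls at heights $\pm\ell$ we prove that the mass is asymptotic to $c\,\ell^{-3/8}e^{-\sqrt{\pi/2}\,\ell}$, and that the scaling limit is the massless Sinh-Gordon field with $\beta^2=8\pi$. The lattice Sinh-Gordon model has the same limit for every $\beta^2>8\pi$. The a priori estimates for one wall come from the elliptic stochastic quantization equation, in which a wall is an exponential interaction of infinite charge.
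\end{abstract}

\noindent\textbf{A.M.S. subject classification:} 60G60, 60G70, 60H15, 81T08, 82B41

\noindent\textbf{Keywords:} entropic repulsion, Gaussian free field, stochastic quantization, critical multiplicative chaos, Liouville field, Sinh-Gordon model

\section{Introduction}

A basic question about a random interface is how it reacts to an obstacle. In the simplest model the interface over a finite set $\Lambda\subset\Z^2$ has the law
\begin{equation}\label{eq:measure}
\frac1Z\exp\Big(-\frac12(\phi,-\Delta_\Lambda\phi)-\sum_{x\in\Lambda}W_x(\phi_x)+(J,\phi)\Big)\dd\phi .
\end{equation}
Here $\Delta\phi_x=\sum_{y\sim x}(\phi_y-\phi_x)$, the index $\Lambda$ denotes zero boundary values, the functions $W_x$ are convex and $J$ is a source. For $W=J=0$ this is the discrete Gaussian free field (DGFF). We are interested in three potentials:
\begin{itemize}
\item one hard wall over a set $A\subset\Lambda$, which conditions the DGFF to be nonnegative on $A$;
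\item two hard walls, which condition it on $|\phi_x|\le\ell$ for all $x$;
\item the massless lattice Sinh-Gordon model of charge $\beta$,
\begin{equation}\label{eq:W}
W_x(s)=e^{\beta(s-\ell)}+e^{\beta(-s-\ell)}=2e^{-\beta\ell}\cosh(\beta s),
\end{equation}
which becomes the previous example when $\beta=\infty$.
\end{itemize}
The first two are classical problems, see Bricmont, El Mellouki and Fr\"ohlich \cite{BEF} and the survey \cite{Ve}. To describe what is known we put
\[
\alpha=\sqrt{8\pi},\qquad Q=\frac4\alpha=\sqrt{\frac2\pi},\qquad m_N=Q\log N-\frac38Q\log\log N .
\]
The maximum of the DGFF in a box of side $N$ is $m_N+O(1)$, and its extremal process is understood through the work of Bramson, Ding and Zeitouni \cite{BrDZ} and of Biskup and Louidor \cite{BL1,BL2,BL3}.

A single wall repels the field. In dimension $d\ge3$ the height was found in \cite{BDZ}, and Deuschel and Giacomin \cite{DG} proved that the recentred field converges locally to the free field. In $d=2$, Bolthausen, Deuschel and Giacomin \cite{BDG} showed that the height is $(Q+o(1))\log N$. Fels, Louidor and Wu \cite{FLW} recently obtained second order asymptotics for the probability of the conditioning event, and much finer results exist on the tree \cite{FHL}. To our knowledge, the exact centring and the limit of the conditioned planar field have remained open.

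Two walls make the field massive. The mass is exponentially small in $\ell$ \cite{BEF}, and Sakagawa \cite{Sa} identified the exponential rate. We know of no result on the prefactor or on a scaling limit; see \cite{Wi} for related work on branching random walk. For the massless Sinh-Gordon model at subcritical charge, a mass gap was recently proved in \cite{ABHZ} (hierarchical model) and \cite{ABBD} (plane). The behaviour beyond the self-dual charge $\beta=\alpha$ is debated in physics: a massless phase is suggested in \cite{KLM} and a freezing transition in \cite{BeLe}.

\medskip

In this paper we find the scaling limits of all three models. We start from the way Barashkov and De Vecchi \cite{BDV} treat the massive Sinh-Gordon model for $\beta^2<4\pi$. Following \cite{PS,ADG}, they realize \eqref{eq:measure} as a section of the solution of an elliptic SPDE on $\R^2\times\Lambda$. They test this equation, or the difference of two such equations, against a weighted function of the solution. The singular nonlinearity then enters through its sign, so the estimates are uniform in the lattice spacing.

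An estimate which uses only the sign is also uniform in the charge, and therefore survives the limit $\beta\to\infty$. For one wall the same argument gives something more: the solution is a \emph{convex} function of the boundary values. By Jensen's inequality, the rough random boundary values produced by the Markov property can then be replaced by their mean. This leads to a deterministic recursion over scales, and to a bound which does not depend on the boundary values at all (Theorem \ref{thm:apriori}). It is a stochastic version of the Keller--Osserman bound \cite{Ke,Os} for $\Delta u=e^u$. With two walls convexity is lost, and we replace it by an inequality of Simon--Lieb type \cite{Si,Li,BFS}. In both cases the extremal theory of \cite{BL2,BL3} turns each wall into a critical multiplicative chaos.

For a bounded open set $D\subset\R^2$ let $D_N=\{x\in\Z^2:\dist_\infty(x/N,D^c)>1/N\}$. A lattice field acts on test functions by $\phi(f)=N^{-2}\sum_x\phi_xf(x/N)$. Convergence of fields means convergence in law of $\phi(f)$ for every continuous compactly supported $f$. We write $R_V(x)$ for the conformal radius of $V$ at $x$. Our main results are the following.

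\begin{theorem}\label{thm:one}
Let $V$ be a Jordan domain and $D\supset V$ a bounded open set ($D=V$ is allowed). Let $\psi$ be the DGFF on $D_N$ conditioned to be nonnegative on $V_N$. There is a universal constant $c_*$ such that
\begin{equation}\label{eq:height}
\E\psi_x=m_N+Q\log R_V(x/N)+c_*+o(1),
\end{equation}
uniformly for $x/N$ in compact subsets of $V$. In $V$, the field $m_N-\psi$ converges to a law $\nu_V$ which does not depend on $D$. This law is the limit as $t\to+\infty$ of the critical Liouville fields $\nu_{V,t}$ with boundary value $t$ (Definition \ref{def:fields}). It is not Gaussian. If $\Psi:V\to V'$ is a conformal bijection of Jordan domains and $\phi\sim\nu_{V'}$, then $\phi\circ\Psi+Q\log|\Psi'|\sim\nu_V$.
\end{theorem}

\begin{theorem}\label{thm:two}
Fix $\beta\in(\alpha,\infty]$. Let $\langle\cdot\rangle$ be the limit $\Lambda\uparrow\Z^2$ of \eqref{eq:measure} with potential \eqref{eq:W} and $J=0$, and let $\mathsf m(\ell)=-\lim_n n^{-1}\log\langle\phi_0\phi_{(n,0)}\rangle$. There is $c_\beta\in(0,\infty)$ such that
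\begin{equation}\label{eq:mass}
\mathsf m(\ell)=(c_\beta+o(1))\,\ell^{-3/8}e^{-\sqrt{\pi/2}\,\ell},\qquad\ell\to\infty .
\end{equation}
Let $N$ be the largest integer with $m_N\le\ell$. Then $\phi$ converges to $\sigma=\lim_{D\uparrow\R^2}\sigma_D$, where $\sigma_D$ is the massless Sinh-Gordon field of charge $\alpha$ (Definition \ref{def:fields}). The law $\sigma$ is not Gaussian, satisfies the Osterwalder--Schrader axioms, and depends on $\beta$ only through a dilation. Its two point function decays at the exact rate $\lim N\mathsf m(\ell)\in(0,\infty)$.
\end{theorem}

Thus the lattice Sinh-Gordon model freezes beyond the self-dual point. The law $\nu_V$ is the natural candidate for Liouville theory on the pseudosphere \cite{ZZ} at central charge $25$. We do not prove the exact formulas predicted there, and we do not compute $c_*$ or $c_\beta$.

\medskip
\noindent\textbf{Structure of the paper.} Section \ref{sec:setting} fixes the notation and states the results that we quote. In Section \ref{sec:stochastic} we prove that, in a bounded domain, the walls converge to critical chaos jointly with the field. Section \ref{sec:one} contains the stochastic quantization equation, the a priori estimates and the proof of Theorem \ref{thm:one}. Theorem \ref{thm:two} is proved in Section \ref{sec:two}, except for the axioms, which are checked in Appendix \ref{sec:OS}.

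\section{The setting}\label{sec:setting}

We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $N$. The constants $C$ and $c>0$ may change from line to line. We put $S=(-1,1)^2$ and $B_r=S_r=\{x\in\Z^2:|x|_\infty\le r-2\}$.

\subsection{Lattice fields}

Let $G^0_\Lambda=(-\Delta_\Lambda)^{-1}$ and let $\partial\Lambda$ be the outer vertex boundary of $\Lambda$. Imposing boundary values $b$ in \eqref{eq:measure} amounts to adding the source $J^b_x=\sum_{z\sim x,\,z\notin\Lambda}b_z$. The function $\mathcal H_\Lambda b=G^0_\Lambda J^b$ is the harmonic extension of $b$.

For $\beta=\infty$ we read $e^{\beta s}$ as $0$ if $s\le0$ and as $+\infty$ if $s>0$. At fixed $\Lambda$, our measures converge with all their moments as $\beta\to\infty$. It is therefore enough to prove inequalities between moments, and stochastic orderings, for finite $\beta$.

The Brascamp--Lieb inequality \cite{BrLi} gives, for every measure \eqref{eq:measure} and every $f\in\R^\Lambda$,
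\begin{equation}\label{eq:BL}
\log\E\, e^{(f,\phi-\E\phi)}\le\tfrac12(f,G^0_\Lambda f).
\end{equation}
We also use Pr\'ekopa's theorem and the FKG and Griffiths inequalities (see \cite{BrLi,GJ}).

\subsection{Critical multiplicative chaos}

For a field $\phi$ with circle averages $\phi_\varepsilon$ we put
\[
M_\phi=\lim_{\varepsilon\to0}\sqrt{\log(1/\varepsilon)}\;\varepsilon^2e^{\alpha\phi_\varepsilon(x)}\dd x,
\]
the limit being vague and in probability. This definition is local, and $M_{\phi+H}=e^{\alpha H}M_\phi$ for continuous $H$.

\begin{proposition}\label{prop:chaos}
Let $h$ be the Gaussian free field with covariance $(-\Delta_D)^{-1}$ in a Jordan domain $D$. Then $M_h$ exists. Almost surely it is finite, has no atoms and does not charge a given Lebesgue null set. Moreover $\E M_h(U)^{-p}<\infty$ for all $p>0$ and all nonempty open $U\subset D$. If $\Psi:D'\to D$ is a conformal bijection, then $M_{h\circ\Psi+Q\log|\Psi'|}$ is almost surely the pull-back of $M_h$.
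\end{proposition}

\begin{proof}
See \cite{DRSV,JS}, the review \cite{Po}, and \cite{BL3}.
\end{proof}

\subsection{Extremes of the discrete field}

Fix $\beta\in(\alpha,\infty]$. For a field $\phi$ on $D_N$ and $A\subset D$ let
\[
w_N(\phi,A)=\exp\Big(-\sum_{x\in D_N\cap NA}e^{\beta(\phi_x-m_N)}\Big).
\]
We write $H_N\to H$ on $A$ if $H$ is continuous on $\bar A$ and $H_N(x)-H(x/N)\to0$ uniformly on $D_N\cap NA$.

\begin{proposition}[Biskup--Louidor]\label{prop:BL}
There is $\lambda_\beta\in(0,\infty)$ with the following property. Let $D$ be a Jordan domain, $h^N$ the DGFF on $D_N$, and $A\subset D$ a Borel set such that $D\cap\partial A$ is Lebesgue null. If $H_N\to H$ on $A$, then
\[
\E\,w_N(h^N+H_N,A)\longrightarrow\E\exp\big(-\lambda_\beta M_{h+H}(A)\big).
\]
\end{proposition}

\begin{proof}
By \cite{BL2,BL3}, the points $(x/N,h^N_x-m_N)$ converge to a cluster process. The tops of the clusters form a Cox process of intensity $Z^D(\dd x)\otimes e^{-\alpha s}\dd s$, and $Z^D$ has the law of a universal multiple of $M_h$. For $\beta=\infty$ the claim is the convergence of a void probability. For $\beta<\infty$ it is the Laplace transform of the theorem on the glassy phase in \cite{BL2}. That theorem states that $\sum_xe^{\beta(h^N_x-m_N)}\delta_{x/N}$ converges in law to an $(\alpha/\beta)$-stable random measure whose control measure is a multiple of $Z^D$.
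\end{proof}

\begin{definition}\label{def:fields}
Let $D$ be a Jordan domain and $H$ a function harmonic near $\bar D$, for instance a constant. The critical Liouville field $\nu_{D,H}$ is the law of $\phi=h+H$ weighted by $\exp(-\lambda_\infty M_\phi(D))$. The critical Sinh-Gordon field $\sigma_D$ is the law of $h$ weighted by $\exp(-\lambda_\beta M_h(D)-\lambda_\beta M_{-h}(D))$. Both are normalized to be probability measures.
\end{definition}

\section{Stochastic estimates and convergence of the walls}\label{sec:stochastic}

Proposition \ref{prop:BL} concerns one wall, and does not say how the chaos is coupled to the field. We need the following stronger statement.

\begin{theorem}\label{thm:walls}
Let $D$ be a Jordan domain and let $H^\pm_N\to H^\pm$ on $D$. Put
\[
w_N^\pm(A)=w_N(\pm h^N+H_N^\pm,A),\qquad w^\pm(A)=\exp\big(-\lambda_\beta M_{\pm h+H^\pm}(A)\big).
\]
Let $F(h)$ be a continuous function, of at most exponential growth, of finitely many variables $h(f)$ with $f\in C(\bar D)$. Then
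\[
\E\big[F(h^N)\,w_N^+(D)\,w_N^-(D)\big]\longrightarrow\E\big[F(h)\,w^+(D)\,w^-(D)\big].
\]
The same holds without the factors $w_N^-$ and $w^-$.
\end{theorem}

We use the decomposition into a coarse and a fine field of \cite{BrDZ}. For branching Brownian motion, a similar conditional independence of the two extremes appears in \cite{SBM}.

\begin{proof}
By Gaussian integrability we may take $F$ bounded and Lipschitz. Let $q$ run over the open dyadic squares of side $2^{-K}$ contained in $D$. The Markov property gives decompositions into independent terms,
\[
h^N=\Phi^N+\sum_qh^{N,q},\qquad h=\Phi+\sum_qh^q,
\]
where $h^{N,q}$ is the DGFF on $q_N$, $h^q$ is the free field in $q$, and $\Phi^N,\Phi$ are harmonic in each square. The variances of $\sum_qh^{N,q}(f)$ and $\sum_qh^q(f)$ are $O(4^{-K})$. Hence $F(h^N)$ may be replaced by $F(\Phi^N)$, with an error $O(2^{-K})$. By approximation with cylinder functions it also follows that
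\begin{equation}\label{eq:condexp}
\E[X\mid\Phi]\to X\quad\text{in }L^1\text{ as }K\to\infty
\end{equation}
for every bounded measurable function $X$ of $h$.

Choose closed concentric squares $q'\subset q$, with union $A_K$, so large that $M_{\pm h}(D\setminus A_K)\to0$ in probability as $K\to\infty$. This is possible by Proposition \ref{prop:chaos}. By Proposition \ref{prop:BL} applied to $D\setminus A_K$, we may replace $w_N^\pm(D)$ by $w_N^\pm(A_K)$. The error vanishes when $N\to\infty$ and then $K\to\infty$.

Let $p_q^\pm=1-\E[w_N^\pm(q')\mid\Phi^N]$. The variable $1-w_N^+(q')$ is increasing in $h^{N,q}$, while $1-w_N^-(q')$ is decreasing. By the FKG inequality, the conditional expectation of their product lies in $[0,p_q^+p_q^-]$. Given $\Phi^N$ the squares are independent, so a telescoping sum gives
\begin{align*}
0&\le\prod_q(1-p_q^+)(1-p_q^-)-\E\big[w_N^+(A_K)w_N^-(A_K)\mid\Phi^N\big]\\
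&\le\sum_qp_q^+p_q^-\prod_{\tilde q\ne q}(1-p^-_{\tilde q})\le\max_qp_q^+ .
\end{align*}

At fixed $K$, the field $\Phi^N$ converges in law to $\Phi$, uniformly on $A_K$ and jointly with the variables $\Phi^N(f)$. This follows from the convergence of the Green functions and from harmonicity, see \cite{Bi}. We realize the convergence almost surely and apply Proposition \ref{prop:BL} in each $q$. Since $M_{\pm h}=e^{\pm\alpha\Phi}M_{\pm h^q}$ on $q$, we obtain $p_q^\pm\to1-\E[w^\pm(q')\mid\Phi]$. Consequently
\[
\prod_q(1-p_q^\pm)\to\E[w^\pm(A_K)\mid\Phi],\qquad
\lim_N\E\max_qp_q^+\le\E\max_q\big(1-w^+(q')\big).
\]
Now let $K\to\infty$. The first limit tends to $w^\pm(D)$ in $L^1$ by \eqref{eq:condexp}. The last expectation tends to zero because $M_h$ is finite and has no atoms. Finally $F(\Phi)\to F(h)$ in $L^1$. The proof for one wall is the same, without the FKG step.
\end{proof}

\section{Elliptic stochastic quantization of the field above a wall}\label{sec:one}

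\subsection{The equation and a comparison principle}

Assume that the $W_x$ are smooth, convex and nonnegative, and that $W_x,W_x',W_x''$ grow at most exponentially. Let $\xi$ be a white noise on $\R^2\times\Lambda$, and consider the equation
\begin{equation}\label{eq:SQ}
(-\Delta_{\R^2}-\Delta_\Lambda)\Phi+W'(\Phi)=J+\sqrt{4\pi}\,\xi .
\end{equation}

\begin{proposition}[Albeverio--De Vecchi--Gubinelli]
Equation \eqref{eq:SQ} has a continuous strong solution $\Phi^J$ such that $\Phi^J(y,\cdot)$ has the law \eqref{eq:measure} for every $y\in\R^2$.
\end{proposition}

\begin{proof}
This is \cite[Theorem 4]{ADG}, after dividing the field by $\sqrt{4\pi}$. As squared mass we take half the lowest eigenvalue $\gamma>0$ of $-\Delta_\Lambda$. The rest of the action is then convex and bounded below.
\end{proof}

The next lemma is a one-sided form of the uniqueness argument of \cite{BDV}.

\begin{lemma}\label{lem:comparison}
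Let $\Phi,\Phi'$ be continuous random fields with bounded second moments. Suppose that $\Delta_{\R^2}(\Phi-\Phi')$ is continuous and that
\[
(-\Delta_{\R^2}-\Delta_\Lambda)(\Phi-\Phi')+W'(\Phi)-W'(\Phi')\le0 .
\]
Then $\Phi\le\Phi'$ almost surely.
\end{lemma}

\begin{proof}
Put $w=\Phi-\Phi'$ and $e(y)=\sum_xw_+(y,x)^2$. Multiply the inequality by $w_+$ and sum over $x$. The nonlinear term is nonnegative, and $(w_+,-\Delta_\Lambda w)\ge(w_+,-\Delta_\Lambda w_+)\ge\gamma e$. Hence $\Delta_{\R^2}e\ge2\gamma e$ in the sense of distributions. Let $\rho(y)=(1+\varepsilon|y|^2)^{-2}$, with $\varepsilon$ so small that $|\Delta\rho|\le\gamma\rho$. Almost surely $\int\rho e<\infty$, so we may test with $\rho$. This gives $\gamma\int\rho e\ge2\gamma\int\rho e$, and $e=0$.
\end{proof}

\begin{proposition}\label{prop:order}
The solution $\Phi^J$ increases when $J$ increases or $W'$ decreases, and
\begin{equation}\label{eq:response}
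\Phi^{J'}-\Phi^J\le G^0_\Lambda(J'-J)_+ .
\end{equation}
If every $W_x'$ is concave, then $\Phi^{(J+J')/2}\le\frac12(\Phi^J+\Phi^{J'})$.
\end{proposition}

\begin{proof}
The monotonicity is immediate from Lemma \ref{lem:comparison}. Since $W'$ is nondecreasing, $\Phi^J+G^0_\Lambda(J'-J)_+$ is a supersolution of the equation with source $J'$. If $W'$ is concave, $\frac12(\Phi^J+\Phi^{J'})$ is a supersolution of the equation with source $(J+J')/2$. In both cases the lemma applies.
\end{proof}

For $A\subset\Lambda$ let $\PP^{b,J}_{\Lambda,A}$ be the law of the DGFF on $\Lambda$ with boundary values $b$ and source $J$, conditioned to be nonnegative on $A$. Let $v^{b,J}_{\Lambda,A}$ be its mean, extended by $b$ outside $\Lambda$. We omit $J$ if it is zero, and $A$ if it equals $\Lambda$. This law is the limit $\beta\to\infty$ for the potentials $W_x(s)=\mathbf 1_A(x)e^{-\beta s}$, whose derivatives are concave. Proposition \ref{prop:order} therefore gives:
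\begin{itemize}
\item[(P1)] $\PP^{b,J}_{\Lambda,A}$ is stochastically increasing in $b$, $J$ and $A$;
\item[(P2)] $v^{b',J'}_{\Lambda,A}-v^{b,J}_{\Lambda,A}\le\mathcal H_\Lambda(b'-b)_++G^0_\Lambda(J'-J)_+$;
\item[(P3)] $v^{b,J}_{\Lambda,A}(x)$ is a convex function of $b$.
\end{itemize}
In particular, for a constant $a$, the difference $v^a_\Lambda-a$ is nonnegative and nonincreasing in $a$. Property (P3) is a relative of the GHS inequality, valid for boundary values of either sign. We use it in the following form.

\begin{corollary}\label{cor:jensen}
Let $v=v^{b,J}_{\Lambda,A}$ and $\Lambda'\subset A$. If $v\ge a$ on $\partial\Lambda'$, then $v\ge v^a_{\Lambda'}-G^0_{\Lambda'}J_-$ on $\Lambda'$. In particular $v^a_\Lambda$ is nondecreasing in $\Lambda$.
\end{corollary}

\begin{proof}
Let $\psi\sim\PP^{b,J}_{\Lambda,A}$. By the Markov property and (P3), we have $v=\E\,v^{\psi,J}_{\Lambda'}\ge v^{v,J}_{\Lambda'}$ on $\Lambda'$. Now use (P2). The last claim follows because $v^a_\Lambda\ge a$.
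\end{proof}

\subsection{A priori estimates}

\begin{theorem}\label{thm:apriori}
There is a universal constant $C$ with the following property. If $r\ge3$, $x+B_r\subset A$ and $J\ge-r^{-2}$ on $x+B_r$, then for all $\Lambda$ and $b$
\[
v^{b,J}_{\Lambda,A}(x)\ge m_r-C .
\]
\end{theorem}

We first estimate the repulsion on a single scale.

\begin{lemma}\label{lem:push}
There are $t_0$ and $r_0\ge3$ such that $v^{m_r-t}_{B_r}(0)\ge m_r-t+2$ for all $t\ge t_0$ and $r\ge r_0$.
\end{lemma}

\begin{proof}
Let $A=\{|x|_\infty\le r/2\}$ and $Z_r(a)=\mathbb P(h^r+a\ge0\text{ on }A)$, where $h^r$ is the DGFF on $B_r$. For $y\in A$ let $\varrho_y\ge0$ be the density of $\psi_y$ at $0$ under $\PP^a_{B_r,A}$. Then $(\log Z_r)'(a)=\sum_{y\in A}\varrho_y$. Since $G^0_{B_r}(0,\cdot)\ge c$ on $A$, (P1) and Gaussian integration by parts give
\[
v^a_{B_r}(0)-a\ge v^a_{B_r,A}(0)-a=\sum_{y\in A}G^0_{B_r}(0,y)\varrho_y\ge c\,(\log Z_r)'(a).
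\]
The function $\log Z_r$ is concave. At $a=m_r-t$ the right side is thus at least $c\,t^{-1}\log(Z_r(m_r)/Z_r(m_r-t))$. By Proposition \ref{prop:BL},
\[
Z_r(m_r-t)\to\E\exp\big(-\lambda_\infty e^{\alpha t}M_h([-\tfrac12,\tfrac12]^2)\big)>0 .
\]
The limit is $O(e^{-pt})$ for every $p$, because the chaos has all negative moments. This proves the claim for one large $t_0$ and all large $r$. It extends to $t\ge t_0$ since $v^a_{B_r}-a$ is nonincreasing in $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:apriori}]
Write $v=v^{b,J}_{\Lambda,A}$. As $v\ge0$ on $A$, we may assume $r\ge r_0$. For $n=2^kr_0\le r$ let
\[
a(n)=\min\{v(z):|z-x|_\infty\le r-n\}.
\]
If $|z-x|_\infty\le r-2n$, then $v\ge a(n)$ on $\partial(z+B_n)$. Also $G^0_{z+B_n}J_-\le n^2r^{-2}\le1$. Corollary \ref{cor:jensen} gives
\[
a(2n)\ge v^{a(n)}_{B_n}(0)-1 .
\]
Let $t=\max(t_0,m_{r_0})$, so that $a(r_0)\ge0\ge m_{r_0}-t$. Suppose that $a(n)\ge m_n-t$. By (P1) and Lemma \ref{lem:push}, $a(2n)\ge m_n-t+1\ge m_{2n}-t$, since $Q\log2<1$. By induction $v(x)\ge m_n-t$ for some $n>r/2$.
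\end{proof}

\begin{corollary}\label{cor:laplace}
Let $\psi\sim\PP^b_{\Lambda,A}$, let $0\le f\le1$ with $f(x/N)=0$ for $x\in\Lambda\setminus A$, and let $2\le s\le N^2$. With $d_x=\dist_\infty(x,A^c)$,
\[
\log\E\,e^{s(m_N-\psi)(f)}\le sN^{-2}\sum_{x\in A}f(x/N)\Big(C+Q\log\max\big(\sqrt s,N/d_x\big)\Big).
\]
\end{corollary}

\begin{proof}
The left side equals $\int_0^s(m_N-v^{b,J_u}_{\Lambda,A})(f)\,\dd u$, where $J_u=-uN^{-2}f(\cdot/N)$. Apply Theorem \ref{thm:apriori} with $r=\lfloor\min(d_x,N/\sqrt s)\rfloor$, and use $m_N-m_r\le Q\log(N/r)$. If $r<3$, use $v\ge0$ instead.
\end{proof}

\subsection{The Liouville field with infinite boundary values}

Let $D$ be a Jordan domain and $H$ harmonic near $\bar D$. The discrete harmonic extension of $H(\cdot/N)$ from $\partial D_N$ converges uniformly to $H$. By Theorem \ref{thm:walls},
\begin{equation}\label{eq:finite}
m_N-\psi\ \text{ under }\ \PP^{m_N-H(\cdot/N)}_{D_N}\ \text{ converges to }\nu_{D,H},\ \text{ with its mean.}
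\end{equation}
By (P1), $\nu_{D,H}$ is stochastically increasing in $H$, in the sense that the vectors $(\phi(f_i))_{i\le n}$ with $f_i\ge0$ are ordered. We shall use several times the following fact: if two real random variables are stochastically ordered, their Wasserstein distance $W_1$ is the difference of their means. The same bound holds for ordered vectors, summing over the coordinates.

\begin{proposition}\label{prop:ZZ}
For every Jordan domain $D$ the limit $\nu_D=\lim_{t\to\infty}\nu_{D,t}$ exists, and the means increase to the mean of $\nu_D$. On domains with analytic boundary, $\nu_D$ is conformally covariant and has mean $-p_D$, where
\[
p_D=c_*+Q\log R_D
\]
and $c_*$ is a universal constant.
\end{proposition}

\begin{proof}
For $0\le f\in C_c(D)$, Theorem \ref{thm:apriori} and \eqref{eq:finite} bound the mean of $\phi(f)$ under $\nu_{D,t}$ from above, uniformly in $t$. The laws increase with $t$, so their finite dimensional marginals are Cauchy in $W_1$. The limit is a law on $\mathcal D'(D)$ by the Minlos theorem.

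A conformal bijection $\Psi:D\to D'$ of analytic Jordan domains extends conformally to a neighbourhood of $\bar D$. Thus $H=Q\log|\Psi'|$ is harmonic there. By Proposition \ref{prop:chaos}, the map $\phi\mapsto\phi\circ\Psi+H$ sends $\nu_{D',t}$ to $\nu_{D,t+H}$. The latter lies between $\nu_{D,t-C}$ and $\nu_{D,t+C}$, and letting $t\to\infty$ proves the covariance.

On the unit disc, the mean of $\phi+Q\log R_D$ is therefore a M\"obius invariant distribution, hence a constant $-c_*$. The covariance gives the mean on the other analytic domains.
\end{proof}

\subsection{Convergence of the conditioned field}

We define $p_V=c_*+Q\log R_V$ for every Jordan domain. There are analytic Jordan domains $V^-\Subset V\Subset V^+$ for which $p_{V^\pm}$ are arbitrarily close to $p_V$ on a given compact set. Indeed, take level curves of the interior and exterior Riemann maps and use Carath\'eodory's kernel theorem.

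\begin{proof}[Proof of Theorem \ref{thm:one}]
Let $v=\E\psi$ and $x_N/N\to x\in V$. Fix $V^\pm$ with $x\in V^-$. Let $\varepsilon$ be small compared with the distances between $x$, $\partial V^-$, $\partial V$ and $\partial V^+$. Let $f$ be a continuous probability density supported in the ball $B(x,\varepsilon)$. Below, $z$ is any lattice point with $z/N\in B(x,\varepsilon)$.

\emph{Lower bound.} The set $\Lambda'=V_N^-+x_N-z$ is at distance at least $cN$ from $V_N^c$. By Theorem \ref{thm:apriori} there is $t$, independent of $N$ and $z$, with $v\ge m_N-t$ on $\partial\Lambda'$. By Corollary \ref{cor:jensen},
\[
v(x_N)-m_N\ge v^{m_N-t}_{V_N^-}(z)-m_N .
\]
Average over $z$ with weight $f$, and use \eqref{eq:finite} and Proposition \ref{prop:ZZ}. We get $\liminf(v(x_N)-m_N)\ge\int p_{V^-}f$. Letting $\varepsilon\to0$ and $V^-\uparrow V$,
\begin{equation}\label{eq:lower}
\liminf_N\,(v(x_N)-m_N)\ge p_V(x).
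\end{equation}
This argument only requires that the wall eventually covers each compact subset of $V$.

\emph{Upper bound.} Choose an integer $K$ with $D\subset KS$. By (P1) and Corollary \ref{cor:jensen},
\[
v\le v^{m_N}_{B_{KN}}\le m_N+C\sqrt{\log N}.
\]
The last step holds because the conditioning event has probability bounded below, by Proposition \ref{prop:BL}. The function $v$ is harmonic on $D_N\setminus V_N$ and vanishes outside $D_N$. A simple random walk started at distance at least $\varepsilon N$ from $NV$ leaves $B_{KN}$ before hitting $V_N$ with probability bounded below, since $\R^2\setminus\bar V$ is connected. Hence $v(y)\le(1-c)m_N$ at such points $y$. For fixed $t$ and small $s>0$, \eqref{eq:BL} then gives
\begin{equation}\label{eq:tail}
\E(\psi_y-m_N+t)_+\le s^{-1}\exp\big(-s(cm_N-t)+Cs^2\log N\big)\to0 .
\end{equation}

Let $\Lambda'=(V_N^++x_N-z)\cap D_N$. Each $y\in\partial\Lambda'$ either lies outside $D_N$, where $\psi_y=0$, or satisfies \eqref{eq:tail}. Condition on $\psi$ outside $\Lambda'$, and apply (P1), (P2) and Corollary \ref{cor:jensen}:
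\[
v(x_N)\le v^{m_N-t}_{\Lambda'}(x_N)+o(1)\le v^{m_N-t}_{V_N^+}(z)+o(1).
\]
Subtract $m_N$ and average over $z$. Then let $N\to\infty$, $t\to\infty$, $\varepsilon\to0$ and $V^+\downarrow V$, in this order. With \eqref{eq:lower} this proves \eqref{eq:height}, which is locally uniform because the sequence $x_N$ was arbitrary.

\emph{Convergence in law.} Let $V_N^\circ$ be the set of sites of $V_N$ whose neighbours all lie in $V_N$. Let $\psi^\circ\sim\PP^0_{V_N^\circ}$ and $\psi^t\sim\PP^{m_N-t}_{V_N}$. Both $\psi$ and $\psi^t$ are nonnegative on $\partial V_N^\circ$, so both dominate $\psi^\circ$ by (P1). For $0\le f\in C_c(V)$ we have
\begin{gather*}
\lim_N\E(\psi-m_N)(f)=\int p_Vf,\qquad \liminf_N\E(\psi^\circ-m_N)(f)\ge\int p_Vf,\\
\lim_t\lim_N\E(\psi^t-m_N)(f)\le\int p_Vf .
\end{gather*}
The second relation is \eqref{eq:lower} for $\psi^\circ$. The third follows from $v^{m_N-t}_{V_N}\le v^{m_N-t}_{V_N^+}$ and Proposition \ref{prop:ZZ}. Hence the $W_1$ distances between the marginals of the three fields vanish as $N\to\infty$ and then $t\to\infty$. By \eqref{eq:finite}, $m_N-\psi$ converges to $\nu_V$.

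\emph{Conformal covariance.} The law $\PP^0_{V_N}$ dominates $\PP^0_{V_N^-}$. By what we have just proved and \eqref{eq:height}, $\nu_{V^-}\to\nu_V$ as $V^-\uparrow V$. A conformal bijection $V\to V'$ maps an analytic exhaustion of $V$ to one of $V'$. The covariance therefore follows from Proposition \ref{prop:ZZ}.

\emph{The limit is not Gaussian.} Let $0\le g\in C_c^\infty(V)$ be nonzero, $g_N=g(\cdot/N)$ and $Y_N=(-\Delta g_N,\psi)$. Without the conditioning, $Y_N$ is the Gaussian coordinate of the field along $g_N$, and its variance tends to $\|\nabla g\|_2^2$. The conditioning multiplies its density by a nondecreasing function. So the limit $\phi(\Delta g)$ of $Y_N$ is not constant, and $\phi(f)$ is nondegenerate for some $f\ge0$. By Corollary \ref{cor:laplace}, $\log\nu_V(e^{s\phi(f)})=O(s\log s)$ as $s\to\infty$. No nondegenerate Gaussian variable has this property.
\end{proof}

\section{Two walls and the Sinh-Gordon model}\label{sec:two}

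From now on $W$ is given by \eqref{eq:W} and $N$ is as in Theorem \ref{thm:two}, so that $\ell=m_N+o(1)$. We write $\langle\cdot\rangle_{\Lambda,J}$ for the expectation in \eqref{eq:measure}, and
\[
u_{\Lambda,J}(x)=\langle\phi_x\rangle_{\Lambda,J},\qquad G_\Lambda(x,y)=\langle\phi_x\phi_y\rangle_{\Lambda,0}.
\]
By Theorem \ref{thm:walls}, $\langle\cdot\rangle_{D_N,0}$ converges to $\sigma_D$, together with its exponential moments. For $J\ge0$, the Griffiths inequalities show that all moments are nonnegative and nondecreasing in $\Lambda$ and $J$. By \eqref{eq:response}, $u_{\Lambda,J}\le G^0_\Lambda J$ and $G_\Lambda\le G^0_\Lambda$.

\subsection{A finite size criterion}

For $x\in\Lambda$ and $z\in\partial\Lambda$ define
\[
\Pi_\Lambda(x,z)=\sum_{y\sim z}G_\Lambda(x,y),\qquad\theta_\Lambda(x)=\sum_{z\in\partial\Lambda}\Pi_\Lambda(x,z).
\]
Without the walls, $\Pi_\Lambda$ would be the harmonic measure and $\theta_\Lambda$ would equal $1$. The next lemma is the Simon--Lieb inequality with a source. Its proof uses the random walk representation of \cite{BFS}.

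\begin{lemma}\label{lem:SL}
For $x\in\Lambda\subset\Lambda'$ and $J\ge0$ we have $\theta_{\Lambda'}(x)\le\theta_\Lambda(x)\le1$ and
\begin{equation}\label{eq:SL}
u_{\Lambda',J}(x)\le u_{\Lambda,J}(x)+\sum_{z\in\partial\Lambda}\Pi_\Lambda(x,z)\,u_{\Lambda',J}(z).
\end{equation}
\end{lemma}

\begin{proof}
Take $\beta<\infty$. Then $W(s)=F(s^2)$, where $F$ is entire with nonnegative Taylor coefficients. For $L\in[0,\infty)^{\Lambda'}$ replace $W(\phi_y)$ by $F(\phi_y^2+2L_y)$. Let $\langle\cdot\rangle_{\Lambda',J,L}$ be the resulting expectation, and $\zeta_{\Lambda',J}(L)$ the ratio of its partition function to the one at $L=0$. Then
\[
\log\zeta_{\Lambda',J}(L)=-2\int_0^1\sum_yL_y\big\langle F'(\phi_y^2+2sL_y)\big\rangle_{\Lambda',J,sL}\,\dd s .
\]
For $L$ supported in $\Lambda$, the Griffiths inequalities give
\begin{equation}\label{eq:griffiths}
\zeta_{\Lambda',J}(L)\le\zeta_{\Lambda,J}(L)\le\zeta_{\Lambda,0}(L),\qquad0\le\langle\phi_z\rangle_{\Lambda',J,L}\le u_{\Lambda',J}(z).
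\end{equation}

The function $U(x,L)=\zeta_{\Lambda',J}(L)\langle\phi_x\rangle_{\Lambda',J,L}$ is bounded. Integration by parts in $\phi_x$ shows that $\Delta U+\partial_{L_x}U+J_x\zeta_{\Lambda',J}=0$ for $x\in\Lambda'$. Let $X$ be the random walk with generator $\Delta$, $L^t$ its local times, and $\tau$ its exit time from $\Lambda$. Dynkin's formula gives
\begin{equation}\label{eq:dynkin}
u_{\Lambda',J}(x)=E_x\int_0^\tau J_{X_t}\,\zeta_{\Lambda',J}(L^t)\,\dd t+E_x\,U(X_\tau,L^\tau).
\end{equation}
For $\Lambda'=\Lambda$ the last term vanishes. Linearizing this case in $J$, we get $G_\Lambda(x,y)=E_x\int_0^\tau\mathbf 1_{X_t=y}\,\zeta_{\Lambda,0}(L^t)\dd t$. The walk crosses each edge at rate one, so
\[
\Pi_\Lambda(x,z)=E_x\big[\mathbf 1_{X_\tau=z}\,\zeta_{\Lambda,0}(L^\tau)\big].
\]
Inserting \eqref{eq:griffiths} in \eqref{eq:dynkin} proves \eqref{eq:SL}. Finally, $\theta_\Lambda(x)=E_x\zeta_{\Lambda,0}(L^\tau)$, and $\zeta_{\Lambda,0}(L)\le1$ is nonincreasing in both $\Lambda$ and $L$.
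\end{proof}

\begin{lemma}\label{lem:strict}
There is $\delta>0$ such that $\theta_{B_{2N}}(0)\le1-\delta$ for all large $\ell$.
\end{lemma}

\begin{proof}
For $x,y\in\Lambda$ let $k(x,y)=\mathbf 1_{x=y}+\Delta_yG_\Lambda(x,y)$. For finite $\beta$, integration by parts gives $k(x,y)=\partial_{J_x}\langle W'(\phi_y)\rangle_{\Lambda,J}$ at $J=0$. Hence $k\ge0$ by Proposition \ref{prop:order}. Moreover $\sum_yk(x,y)=1-\theta_\Lambda(x)$. If $0\le g_N\le1$ is supported in $\Lambda$ and $f_N=-\Delta g_N$, testing $k(x,\cdot)$ with $g_N$ gives
\begin{equation}\label{eq:test}
0\le g_N(x)-(G_\Lambda f_N)(x)\le1-\theta_\Lambda(x).
\end{equation}

Take $\Lambda=B_N$ and $g_N=g(\cdot/N)$, with $g\in C_c^\infty(S)$ nonzero and $0\le g\le1$. Since $\sum|f_N|\lesssim1$,
\[
\max_x\big(1-\theta_{B_N}(x)\big)\gtrsim(f_N,g_N)-(f_N,G_{B_N}f_N)\longrightarrow\|\nabla g\|_2^2-\sigma_S(Y^2),
\]
where $Y=\phi(-\Delta g)$. We claim that the limit is positive. Under the free field, $Y$ is Gaussian with variance $\|\nabla g\|_2^2$, and $h=Yg/\|\nabla g\|_2^2+h'$ with $h'$ independent of $Y$. Under $\sigma_S$ its density is multiplied by a positive function $\omega(Y)$. On the lattice the corresponding function is even and log-concave, so $\omega$ is nonincreasing in $|Y|$. It tends to zero at infinity, because $M_{h'}$ charges $\{g>0\}$. Hence $\sigma_S(Y^2)<\|\nabla g\|_2^2$.

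So $\theta_{B_N}(x)\le1-\delta$ for some $x\in B_N$. As $B_N\subset x+B_{2N}$, Lemma \ref{lem:SL} concludes the proof.
\end{proof}

\subsection{The infinite volume limit}

Let $\kappa_N(s)=u_{B_{2N},\,sN^{-2}}(0)$, so that $\kappa_N(s)\lesssim s$. Let $\mathcal L_\Lambda(f)=\log\langle e^{\phi(f)}\rangle_{\Lambda,0}$.

\begin{proposition}\label{prop:volume}
Let $\ell$ be large and $0\le f\le s$. Let $\Lambda\subset\Lambda'$, and suppose that the support of $f(\cdot/N)$ is at distance at least $RN$ from $\Lambda^c$, where $R>0$. With $\|f\|_{1,N}=N^{-2}\sum_xf(x/N)$,
\begin{equation}\label{eq:volume}
\mathcal L_\Lambda(f)\lesssim\kappa_N(s)\|f\|_{1,N},\qquad
0\le\mathcal L_{\Lambda'}(f)-\mathcal L_\Lambda(f)\lesssim s\,e^{-cR}\|f\|_{1,N}.
\end{equation}
Moreover $\sum_yG_\Lambda(x,y)\lesssim N^2$. The constants do not depend on $\Lambda,\Lambda',f,s,R$.
\end{proposition}

\begin{proof}
Let $0\le J\le sN^{-2}$ and let $x$ maximize $u_{\Lambda,J}$. Apply \eqref{eq:SL} to $(x+B_{2N})\cap\Lambda\subset\Lambda$. Only points $z\in\partial(x+B_{2N})$ contribute to the sum, and their total weight is at most $\theta_{B_{2N}}(0)$. Lemma \ref{lem:strict} gives
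\begin{equation}\label{eq:max}
\max u_{\Lambda,J}\le\delta^{-1}\kappa_N(s).
\end{equation}
Linearizing at $s=0$ proves the bound on $G_\Lambda$.

Next, $\theta_\Lambda=G_\Lambda J^1$, where the source $J^1$ is supported on the neighbours of $\Lambda^c$. If $\dist_\infty(x,\Lambda^c)\ge2N$, the linearization of \eqref{eq:SL} for $x+B_{2N}\subset\Lambda$ gives $\theta_\Lambda(x)\le(1-\delta)\max_{\partial(x+B_{2N})}\theta_\Lambda$. By iteration, $\theta_\Lambda(x)\lesssim e^{-c\dist(x,\Lambda^c)/N}$.

Finally, $\mathcal L_\Lambda(f)=\int_0^1u_{\Lambda,tJ}(f)\,\dd t$ with $J=N^{-2}f(\cdot/N)$. Both estimates in \eqref{eq:volume} now follow from \eqref{eq:SL} and \eqref{eq:max}.
\end{proof}

\begin{theorem}\label{thm:sigma}
The limits $\langle\cdot\rangle$ and $\sigma=\lim_{D\uparrow\R^2}\sigma_D$ exist and do not depend on the exhaustion. As $\ell\to\infty$, $\langle\cdot\rangle$ converges to $\sigma$ with all moments. The law $\sigma$ is not Gaussian.
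\end{theorem}

\begin{proof}
Moments increase with the domain, and $\mathcal L_\Lambda(f)\le\mathcal L_\Lambda(|f|)$. So \eqref{eq:volume} bounds all exponential moments uniformly, and both infinite volume limits exist. For $f\ge0$, \eqref{eq:volume} shows that $\mathcal L_{D_N}(f)$ converges as $D\uparrow\R^2$, uniformly in $\ell$. We may thus exchange the limits, and $\langle e^{\phi(f)}\rangle\to\sigma(e^{\phi(f)})$. The Laplace transform of $(\phi(f_i))_{i\le n}$ with $f_i\ge0$ is entire, hence determined by its values on $[0,\infty)^n$. This proves the convergence.

For $x\in B_N$ we have $\kappa_N(s)\le u_{B_{3N},\,sN^{-2}}(x)$. The function $s\mapsto\mathcal L_{B_{3N}}(s\mathbf 1)$ is convex and nonnegative, so
\[
\kappa_N(s)\lesssim\partial_s\mathcal L_{B_{3N}}(s\mathbf 1)\le s^{-1}\mathcal L_{B_{3N}}(2s\mathbf 1)\longrightarrow s^{-1}\log\sigma_{3S}\big(e^{2s\phi(\mathbf 1)}\big).
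\]
Drop the factor $e^{-\lambda_\beta M_{-h}}$ and define $t$ by $\lambda_\infty e^{\alpha t}=\lambda_\beta$. For $s\ge2$, Corollary \ref{cor:laplace} and \eqref{eq:finite} give
\[
\log\sigma_{3S}\big(e^{2s\phi(\mathbf 1)}\big)\le Cs+\log\nu_{3S,t}\big(e^{2s\phi(\mathbf 1)}\big)\le Cs\log s .
\]
By \eqref{eq:volume}, $\log\sigma(e^{s\phi(f)})=O(s\log s)$ for $f\ge0$. On the other hand $\sigma(\phi(f)^2)\ge\sigma_D(\phi(f)^2)>0$ for $f\ne0$ and $D$ large, since $\sigma_D$ is equivalent to the free field. So $\sigma$ is not Gaussian.
\end{proof}

\subsection{Convergence of the mass}

\begin{proof}[Proof of Theorem \ref{thm:two}]
The state $\langle\cdot\rangle$ is invariant under the lattice symmetries. It is reflection positive for lines through sites and between sites, being a limit of nearest neighbour ferromagnets in symmetric boxes. Hence $G(x)=\langle\phi_0\phi_x\rangle$ has the spectral representation (see \cite{GJ})
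\[
G(x)=\int e^{-E|x_1|+ikx_2}\rho(\dd E,\dd k),\qquad\rho\ge0,
\]
and $\mathsf m(\ell)$ is the bottom of the support of $\rho$ in $E$. Let $f$ be supported in $\{x_1>0\}$ and let $\Theta f$ be its reflection. For $y\in N^{-1}\Z^2$ with $y_1\ge0$ it follows that
\begin{equation}\label{eq:RP}
\big|\langle\phi(\Theta f)\,\phi(f(\cdot-y))\rangle\big|\le e^{-N\mathsf m(\ell)y_1}\langle\phi(\Theta f)\phi(f)\rangle .
\end{equation}

The positive measures $N^{-2}\sum_xG(x)\delta_{x/N}$ have bounded mass by Proposition \ref{prop:volume}. By Theorem \ref{thm:sigma} they converge vaguely to the covariance $\mathcal G$ of $\sigma$. Define its decay rate by
\[
\mathsf m_*=\sup\Big\{a\ge0:\ \sup_y e^{a|y|_\infty}\,\mathcal G(y+[0,1]^2)<\infty\Big\}.
\]
Passing to the limit in \eqref{eq:RP} with $f\ge0$ gives $\limsup N\mathsf m(\ell)\le\mathsf m_*$. This upper limit is finite. Otherwise \eqref{eq:RP} would force $\mathcal G$ to be supported at the origin. That is impossible, because the covariance of $\sigma$ dominates that of $\sigma_S$, which is nonzero and has a density (it is bounded by the Green function of $S$).

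Conversely, linearizing \eqref{eq:SL} and iterating over translates of $B_{KN}$ gives
\begin{equation}\label{eq:criterion}
N\mathsf m(\ell)\ge-K^{-1}\log\theta_{B_{KN}}(0).
\end{equation}
Choose $0\le g\le1$ equal to $1$ on $(K-2)S$ and supported in $(K-1)S$, with second derivatives bounded uniformly in $K$. By \eqref{eq:test}, $\theta_{B_{KN}}(0)\le\sum_yG(y)|\Delta g_N(y)|$. For $a<\mathsf m_*$ we obtain
\[
\limsup_{\ell\to\infty}\theta_{B_{KN}}(0)\le C\,\mathcal G\big(\{K-3\le|y|_\infty\le K\}\big)\le C_aKe^{-aK}.
\]
Letting $K\to\infty$ in \eqref{eq:criterion} shows that $\liminf N\mathsf m(\ell)\ge a$. Hence $N\mathsf m(\ell)\to\mathsf m_*<\infty$. The limit is positive by \eqref{eq:criterion} with $K=2$ and Lemma \ref{lem:strict}.

The relation $\ell=m_N+o(1)$ gives $N=(1+o(1))(\ell/Q)^{3/8}e^{\ell/Q}$, and \eqref{eq:mass} follows. By Proposition \ref{prop:chaos}, a dilation by $r$ multiplies both $M_h$ and $M_{-h}$ by $r^4$, so a change of $\lambda_\beta$ amounts to a dilation of $\sigma$. The remaining claims are Theorem \ref{thm:sigma} and Proposition \ref{prop:OS}.
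\end{proof}

\appendix
\section{The Osterwalder--Schrader axioms}\label{sec:OS}

We use the axioms for the moments of a measure, in the form listed in \cite[Appendix A]{BDV}.

\begin{proposition}\label{prop:OS}
The moments $S_n$ of $\sigma$ satisfy regularity, Euclidean invariance, reflection positivity, symmetry and clustering, and $S_2$ decays exponentially.
\end{proposition}

\begin{proof}
By \eqref{eq:volume}, $\log\sigma(e^{\phi(f)})\le C\|f\|_1\|f\|_\infty$. Thus $\sigma$ is a measure on $\mathcal S'(\R^2)$, and H\"older's inequality gives the regularity bound
\[
|S_n(f_1\otimes\dots\otimes f_n)|\le C^n\sqrt{n!}\prod_i\big(\|f_i\|_1+\|f_i\|_\infty\big).
\]
The family $\sigma_D$ is covariant under isometries and its limit does not depend on the exhaustion, so $\sigma$ is Euclidean invariant. Reflection positivity is inherited from the lattice, and symmetry is clear.

For clustering, let $f,f'\ge0$ have compact support. Apply \eqref{eq:volume} to $f+f'(\cdot-y)$, with $\Lambda$ the union of two nonadjacent boxes of radius $N|y|/4$ around the two supports. The fields in these boxes are independent. In the limit we get
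\[
\log\sigma\big(e^{\phi(f)+\phi(f'(\cdot-y))}\big)=\log\sigma\big(e^{\phi(f)}\big)+\log\sigma\big(e^{\phi(f')}\big)+O(e^{-c|y|}).
\]
By Vitali's theorem all joint moments factorize as $|y|\to\infty$, and the regularity bound extends this to Schwartz functions. The exponential decay of $S_2$ is the inequality $\mathsf m_*>0$.
\end{proof}

\end{document}
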